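\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\F{\mathcal F}
\def\L{\mathcal L}
\def\O{\mathcal O}
\def\A{\mathcal A}
\def\FF{\mathbb F}
\def\nor{\trianglelefteq}
\def\nle{\not\le}
\def\gp#1{\langle #1\rangle}
\def\ov{\overline}
\def\Aut{\operatorname{Aut}}
\def\phi{\varphi}

\title{Strongly closed subgroups of 2-fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every minimal strongly closed subgroup of a saturated fusion system on a finite $2$-group carries a normal subsystem. In particular, a simple $2$-fusion system has no proper nontrivial strongly closed subgroup.
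\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a saturated fusion system on a finite $p$-group $S$. A subgroup $T$ of $S$ is {\it strongly closed} if no morphism of $\F$ carries an element of $T$ outside $T$. These subgroups are the kernels of the quotient maps of $\F$. The Sylow subgroup of a normal subsystem \cite{Asc08} is strongly closed, but not conversely. So there are two competing notions of simplicity: having no proper nontrivial normal subsystem, which is the accepted one, and having no proper nontrivial quotient. We show that for $p=2$ the first implies the second.

For finite groups the subject begins with the theorems of Glauberman \cite{Gla66} and Goldschmidt \cite{Gol74}. Foote \cite{Foo97} for $p=2$, and Flores and Foote \cite{FF09} for odd $p$, determined when a strongly closed subgroup fails to be Sylow in its normal closure. Oliver and Ruiz \cite{OR21} used this to decide which simple groups have simple fusion systems. The paper \cite{FF09} ends by proposing that the theory be extended to $p$-local finite groups.

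The method of \cite{FF09} is to run through the simple groups, and there is no corresponding list of simple fusion systems. For odd $p$ there are in fact simple fusion systems with proper nontrivial strongly closed subgroups \cite{COS17,HLL,vB}. For $p=2$ their nonexistence would follow from the open conjecture that the Benson--Solomon systems are the only exotic simple $2$-fusion systems. As far as we know, no unconditional proof has appeared.

\subsection{Statement of Results}\

If $R$ is a strongly closed $2$-subgroup of a finite group $M$, let $\O_R(M)$ be the largest normal subgroup $N$ of $M$ in which $R\cap N$ is Sylow. Our starting point is the following result.

\begin{theorem}[Foote \cite{Foo97}]\label{foote}
The normal closure of $R$ in $M/\O_R(M)$ is a direct product $X_1\times\dots\times X_s$, $s\ge 0$, of simple groups $Sz(2^n)$ or $U_3(2^n)$. The image of $R$ is the product of the centers of Sylow $2$-subgroups of the $X_i$.
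\end{theorem}

The main result of this paper is the next theorem.

\begin{theorem}\label{main}
Let $\F$ be a saturated fusion system on a finite $2$-group $S$. Every minimal nontrivial strongly closed subgroup is the Sylow subgroup of a normal subsystem of $\F$. In particular, if $\F$ is simple then $1$ and $S$ are its only strongly closed subgroups.
\end{theorem}

\begin{corollary}\label{cor1}
A saturated fusion system $\F$ on a $2$-group $S\ne1$ is simple if and only if $O^{2'}(\F)=\F$ and $\F$ has no proper nontrivial quotient.
\end{corollary}

\begin{corollary}\label{cor2}
The classifying space of every simple $2$-fusion system is $B\mathbb Z/2$-cellular.
\end{corollary}

Theorem~\ref{main} is derived from two results on a locality $\L$ with a strongly closed subgroup $T$. The terms are defined in Section~2. Roughly, an {\it exceptional} subgroup of $\L$ is one that covers a factor $X_i$ of Theorem~\ref{foote}, and its {\it kernel} is the subgroup of $T$ acting trivially on $X_i$. Put $G=N_\L(T)$. Let $G_0$ be generated by the preimage of $O_{2'}(G/T)$ and the groups $N_H(T)$, for $H$ an exceptional subgroup containing $T$.

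\begin{theorem}\label{rho}
Under Hypothesis~\ref{hyp}, the natural map $G\to G/G_0$ extends to a homomorphism $\L\to G/G_0$.
\end{theorem}

\begin{theorem}\label{kernel}
Assume Hypothesis~\ref{hyp}, and that every local subgroup normalizes each of its components. Then the kernel of every exceptional subgroup containing $T$ is strongly closed.
\end{theorem}

The proofs depend on the classification of finite simple groups through Theorem~\ref{foote} and the FF-module theorem \cite{MS12}, applied to local subgroups. Several of the techniques are borrowed. The descent is Chermak's \cite{Che13}. Pushing up in fusion systems was developed by Aschbacher \cite{Asc10}. The shifting of critical pairs and the count in Lemma~\ref{caseI} follow Stellmacher \cite{Ste86,Ste92}, and Lemma~\ref{tate} adapts an argument of Tate \cite{Tat64}.

Section~2 collects facts on localities and on modules. Section~3 contains the proofs, and Section~4 shows that the hypotheses of Theorem~\ref{main} are needed.

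\section{Preliminary Results}

We refer to \cite{AKO11} for fusion systems and to \cite{Che13,Hen19} for localities. For a $2$-group $R$, let $\A(R)$ be the set of elementary abelian subgroups of maximal rank $d(R)$. Put $J(R)=\gp{\A(R)}$ and $B(R)=C_R(\Omega_1Z(J(R)))$.

\subsection{Localities}\

Call $U\le T$ {\it $T$-centric} if $C_T(U')\le U'$ for every $\F$-conjugate $U'$ of $U$.

\begin{hypothesis}\label{hyp}
$(\L,\Delta,S)$ is a locality over a saturated $2$-fusion system $\F$, and $T$ is strongly closed. A subgroup $P\le S$ lies in $\Delta$ if and only if $P\cap T$ does. Every $T$-centric subgroup lies in $\Delta$, and $C_\L(U)$ is a $2$-group whenever $T\ge U\in\Delta$.
\end{hypothesis}

\begin{lemma}\label{exist}
If $T$ is strongly closed in $\F$ and $C_S(T)\le T$, then some linking locality over $\F$ satisfies Hypothesis~\ref{hyp}.
\end{lemma}

\begin{proof}
Let $\Delta$ consist of the subgroups $P$ with $P\cap T$ $T$-centric. Suppose $P$ is centric radical, with $U=P\cap T$ fully normalized. Then $N_{C_T(U)}(P)$ centralizes $U$ and $P/U$, so it lies in $P$. Hence $P\in\Delta$. By \cite[Theorem A, Proposition 1]{Hen19} it remains to show that each $T$-centric $U$ is quasicentric.

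We use downward induction, so let $U<T$ be fully normalized and put $R=N_T(U)$. Suppose $Z(U)\le X\le C_S(U)$, and that $\alpha\ne1$ is an $\F$-automorphism of $XU$ of odd order centralizing $U$. We may take $XU$ fully normalized in $N_\F(U)$. Since $[R,X]\le U$, the group $[\Aut_R(XU),\alpha]$ centralizes $U$ and $XU/U$, so it lies in $O_2(\Aut_{N_\F(U)}(XU))$. Hence $\alpha$ extends to an automorphism of $XR$ of odd order. This normalizes $R$ by strong closure, and centralizes $R$ because $C_R(U)\le U$. By Thompson's $A\times B$ lemma it acts nontrivially on $C_X(R)$. But $R$ is quasicentric.
\end{proof}

Assume Hypothesis~\ref{hyp} from now on. It passes to partial normal subgroups containing $T$. For $z\in T$ fully centralized, it also passes to $C_\L(z)$ and $C_\L(z)/\gp z$, with $C_T(z)$ in place of $T$.

An {\it object} will mean a member of $\Delta$ contained in $T$, and we write $N(U)=N_\L(U)$. A {\it local subgroup} is a subgroup $M$ of $\L$ in which some object is normal. After a conjugation defined on $M\cap T$ we may assume that $M\cap S$ is Sylow in $M$. Then $R=M\cap T$ is the {\it $T$-part} of $M$, and it is strongly closed in $M$. Put $Q_M=O_2(M)\cap R$. Elements of odd order in $M$ act faithfully on $Q_M$.

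For $N\nor M$ the Frattini argument gives
\begin{equation}\label{frat}
M=\gp{(R\cap N)^M}\,N_M(R\cap N),
\end{equation}
and the fusion in $R$ is generated by that of $\gp{(R\cap N)^M}R$ and $N_M(R\cap N)$.

A local subgroup $P=\gp{R^P}\ne R$ is {\it irreducible} if every normal subgroup $N$ with $N\cap R\nle Q_P$ contains $O^2(P)$. In that case $C_R(\Xi)=Q_P$ for every noncentral $2$-chief factor $\Xi$ of $P$.

We shall use the following criterion several times.

\begin{lemma}\label{object}
Let $C\nor R\le T$, with $C_R(C)\le C$ and $C$ fully normalized. Either $C$ is an object, or $D=N_{C_T(C)}(R)$ is not contained in $R$. The group $D$ normalizes every subgroup between $C$ and $R$.
\end{lemma}

\begin{proof}
If $D\le R$ then $C_T(C)\le R$, so $C$ is $T$-centric. In any case $[D,R]\le C_R(C)\le C$.
\end{proof}

\subsection{Exceptional subgroups}\

The {\it components} of a local subgroup $M$ are the groups $X_i$ that Theorem~\ref{foote} attaches to its $T$-part. A local subgroup $H$ with $T$-part $R$ is {\it exceptional} if the following hold:
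\begin{itemize}
\item $Q=O_2(H)$ lies in $R$;
\item $O=\Phi(H/Q)$ has odd order, and $X=(H/Q)/O$ is a simple group $Sz(q)$ or $U_3(q)$, where $q=2^n\ge4$;
\item $R/Q$ maps onto the center $Z_X$ of a Sylow $2$-subgroup $\Sigma$ of $X$.
\end{itemize}
We call $Q$ the {\it kernel} of $H$ and put $K=O^2(H)$. Note that $H$ is irreducible and $|R:Q|=q$.

Each component $X_i$ of $M$ is covered by an exceptional subgroup $H_i$ with kernel $C_R(X_i)$: take a minimal supplement in the normalizer of that group. Conversely, let $H\le M$ be exceptional with $T$-part $R_1\le R$. Then $H$ projects nontrivially on some $X_i$. Its kernel is $C_{R_1}(X_i)$, because the $2$-local subgroups of $X_i$ are solvable.

\begin{lemma}\label{mod}
Let $H$ be exceptional, $V$ a nontrivial irreducible $\FF_2H$-module, and $t\in R-Q$.
\begin{enumerate}
\item $|[V,t]|\ge q^2$, with equality only if $V$ is the natural module of $Sz(q)$ or $SU_3(q)$.
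\item Either $\dim[V,t]>q/2$ or $\dim C_{[V,t]}(R)\ge n$.
\item If $R$ acts quadratically on $V$, then $O$ acts centrally and $V$ is the natural module or the adjoint module of $SU_3(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Three conjugates of $t$ generate $X$ \cite{MSW94}, hence $H/Q$. So $\dim V\le3\dim[V,t]$.

Suppose that $O$ acts noncentrally. The Frattini quotient of a Sylow subgroup of $O/C_O(V)$ yields a nontrivial $X$-module in odd characteristic, of dimension at most $\frac12\dim V$. This dimension is at least $q(q-1)$ for $U_3(q)$ and $(q-1)\sqrt{q/2}$ for $Sz(q)$; see \cite{LS74}, and \cite{JLPW} for $Sz(8)$. Hence $\dim[V,t]>\max(2n,q/2)$.

Suppose in addition that $R$ is quadratic. Then its orbits on the homogeneous components of a normal subgroup of $H/Q$ inside $O$ have length at most $2$. The stabilizer of such a component meets every conjugate of $Z_X$, and so covers $X$. Thus $H/C_H(V)$ has an extraspecial normal subgroup $E$ of odd order, with $X$ faithful on $E/Z(E)$. Choose a hyperplane $R_1$ of $R/Q$ with $E_1=[C_E(R_1),R]\ne1$. Quadratic action forces $R_1$ to centralize $[V,E_1]$. But $[V,E_1]=V$ since $Z(E)\le E_1$, a contradiction.

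If $O$ acts centrally, apply Steinberg's tensor product theorem. An absolutely irreducible constituent of $V$ is a product of $j\ge1$ twists of natural or adjoint modules. Its field of definition has degree $k\ge n/j$, and $k\ge 2n/j$ if a factor of dimension $3$ occurs. Counting Jordan blocks gives (1). In each factor the fixed space of $Z_X$ has dimension at least $2$ and meets the commutator space of $t$. So $\dim C_{[V,t]}(R)\ge kj\ge n$. Finally, $Z_X$ is not quadratic on a product of two differently twisted factors.
\end{proof}

\begin{lemma}\label{tate}
Let $H$ be exceptional with $T$-part $T$, let $M$ be a local subgroup containing $G$, and put $N=O^2(\O_T(M))$.
\begin{enumerate}
\item If $N\cap T\nle Q$, then $|Q:C_Q(t)|>q^2$ for all $t\in T-Q$.
\item Every elementary abelian normal $2$-subgroup $W$ of $M$ with $W\le N$ lies in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=N_H(T)$, and let $\lambda:E\to\mathfrak B=N_X(\Sigma)$ be the natural map. The group $\mathfrak B/Z_X$ has no nontrivial normal subgroup of odd order. So $\lambda$ induces a homomorphism $NE\to\mathfrak B/Z_X$ that is trivial on $N$. The obstruction to lifting this to $\mathfrak B$ lies in $H^2(NE,Z_X)$, and it vanishes on the subgroup $E$ of odd index. Hence there is a lift $\lambda'$, and $\lambda'(N)=1$ because $N=O^2(N)$. The restriction $\mu$ of $\lambda'$ to $Q$ is an $E$-homomorphism into $Z_X$.

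Let $w\in (N\cap T)-Q$. Write $w=x^2u$, with $x$ a $2$-element of $E$ and $u\in Q$. Since $\lambda'(x^2)=\lambda(x^2)\neq1$, we get $\mu(u)\ne1$. Put $\Xi=Q/\bigcap_{h\in H}(\ker\mu)^h$. A minimal submodule $\Xi_0$ of $\Xi$ has $Z_X$ as an $E$-quotient.

For the natural module $V$ of $SU_3(q)$, the $E$-module $V/[V,\Sigma]$ is irreducible of order $q^2$. For the natural module of $Sz(q)$, and for the adjoint module, it is dual to $Z_X$. Also $Z_X$ is self-dual only if $q=4$. So $\Xi_0$ is neither trivial nor natural, and (1) follows from Lemma~\ref{mod}.

Suppose $W\nle Q$, and take $w\in W$. Then $T=WQ$ is quadratic on $\Xi$. By Lemma~\ref{mod}(3), $X=U_3(4)$ and $O$ acts trivially on $\Xi$. As $[u,x]\in W$, we have $(1+x)^3u=0$ in $\Xi$. We show that this forces $\mu(u)=0$.

By Frobenius reciprocity, $\Xi$ consists of functions $u$ from the nonzero isotropic vectors of $\FF_{16}^3$ to $\FF_4$ with $u(cv)=c^5u(v)$. Here $\mu(u)=u(0,0,1)$. The other isotropic points are $(1,\xi,\eta)$ with $\eta+\bar\eta=\xi\bar\xi$. The element $x$ sends $\xi$ to $\xi+a$ for some $a\ne0$, and $x^2$ sends $\eta$ to $\eta+a\bar a$.

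Let $\Xi^+$ be the largest module of such functions on which $Z_X$ is quadratic. It contains the $8$-dimensional space $\mathcal H$ of Hermitian forms. Quadratic action imposes at least two independent conditions on the five points of a hyperbolic line. So on each such line a member of $\Xi^+$ agrees with a Hermitian form. In particular
$$u(1,\xi,\eta+s)+u(1,\xi,\eta)=\mu(u)s^2+A_u(\xi)s\qquad(s\in\FF_4)$$
for some function $A_u$.

A member of $\Xi^+$ fixed by $Z_X$ is a function of $\xi$. On every circle $\{c+\rho\zeta:\zeta^5=1\}$ it is a combination of $1,\zeta,\zeta^{-1}$. The space of such functions is invariant under affine maps, so it is spanned by monomials $\xi^j$ whose exponents are closed under deleting binary digits. As $j=2$ and $j=8$ are excluded, it is spanned by $1,\xi,\bar\xi,\xi\bar\xi$. Each $A_u$ lies in this space, so $\dim\Xi^+\le9$.

Let $c(u)$ be the coefficient of $\xi\bar\xi$ in $A_u$. On $\mathcal H$ we have $c=\mu$. Thus $c-\mu$ is a functional on $\Xi^+/\mathcal H$ on which the torus acts by a nontrivial character. Since $X$ is perfect and $\dim\Xi^+/\mathcal H\le1$, it is zero. Now $(1+x)^3u=a\bar a\,(A_u(\xi+a)+A_u(\xi))$ has nonconstant part $a\bar a\mu(u)(\bar a\xi+a\bar\xi)$. So $\mu(u)=0$, as required.
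\end{proof}

\begin{lemma}\label{push}
Let $H$ be exceptional with $T$-part $R$.
\begin{enumerate}
\item Some characteristic subgroup $C$ of $R$ is normal in $H$, is not centralized by $K$, and contains $C_R(C)$. If $R=T$, then $H$ and $G$ lie in the local subgroup $N(C)$.
\item Suppose $R<T$, that $H$ lies in a local subgroup $M$ with $T$-part $R$, and that $g\in N_M(R)$. Then $\gp{H,g}$ lies in a local subgroup with larger $T$-part.
\item There are a morphism $\chi:R\to T$ and an exceptional subgroup with $T$-part $T$ whose kernel $Q'$ satisfies $Q\chi=R\chi\cap Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the largest characteristic subgroup of $R$ that is normal in $H$. Suppose $K$ centralizes $C$. By Lemma~\ref{mod}(1), Thompson factorization holds in $H/C$, so $H$ normalizes $\Omega_1Z(R/C)$ or $J(R/C)$. This contradicts the choice of $C$. Hence $C_R(C)\le Q$, so $C_R(C)\nor H$ and $C_R(C)\le C$. This gives (1).

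For (2), let $Q_0$ be the largest subgroup of $R$ normal in $\gp{H,g}$. It is an object containing $C$. If the $T$-part of $N(Q_0)$ is $R$, then $C$ is an object by Lemma~\ref{object}, and $N(C)$ contains $H$, $g$ and $N_T(R)$. Repeated use of (2) gives (3).
\end{proof}

\begin{lemma}\label{untwist}
If $G=G_0$, then every local subgroup normalizes each of its components.
\end{lemma}

\begin{proof}
Suppose $M$ moves a component. Then some $g\in N_M(R)$ moves the kernel of an exceptional subgroup $H_1$ with $T$-part $R$. Any local subgroup containing $\gp{H_1,g}$ also moves a component. By Lemma~\ref{push} we may therefore assume $G\le M$.

Let $O_G$ be the preimage of $O_{2'}(G/T)$. It contains $G\cap\O_T(M)$. It centralizes $\Sigma_i/Z(\Sigma_i)$ for each component $X_i$, so it normalizes $X_i$.

Let $H'$ be any exceptional subgroup containing $T$, and let $N$ be the normal closure of $N_{H'}(T)$ in $G/O_G$. Embedding $H'$ and $G$ in one local subgroup shows that $N$ is a section of a product of Borel subgroups. So $[N,N]$ is a $2$-group. Suppose $x\in N$ moves $X_1$ to $X_2$, and let $h\in N_{H_1}(T)$ generate the torus of $X_1$. Then $[h,x,x]\in[N,N]$ acts on $\Sigma_2/Z(\Sigma_2)$ with odd order greater than $1$. This is absurd. So $G_0$ normalizes every $X_i$.
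\end{proof}

\subsection{Failure of factorization}\

An {\it offender} on a module $Y$ is an elementary abelian group $A\ne 1$ acting faithfully with $|Y:C_Y(A)|\le|A|$. We need the following consequences of the FF-module theorem.

\begin{proposition}\label{ff}
Let $P$ be an irreducible local subgroup with $T$-part $R$, and put $L=O^2(P)$. Let $Y$ be an $\FF_2P$-module with $C_R(Y)=Q_P$. Put $\ov P=P/C_P(Y)$, and suppose $\ov R$ contains an offender. Then $R$ is Sylow in $P$, the group $C_P(Y)/Q_P$ has odd order, and $\ov L$ is a product of factors conjugate under $R$. One of (1) and (2) holds.
\begin{enumerate}
\item {\rm Rank one.} The factors are $SL_2(r)$, $r=2^k>2$, on natural modules; or they are $A_m$, $m=2^k+1\ge3$, on natural permutation modules, in which case we put $r=2$. The group $C_P(Y)R$ lies in a unique maximal subgroup $P_0$, and $P_0$ controls fusion modulo $Q_P$.
\item {\rm Higher rank.} $\ov P$ is generated by proper subgroups $\ov P_j=\gp{\ov R^{\ov P_j}}$, and the groups $[O_2(\ov P_j),O^2(\ov P_j)]$ generate a Sylow $2$-subgroup of $\ov L$. Consider a central extension of $\ov P$ by a group of odd order that is generated by $2$-elements. Its Sylow normalizer is generated by its intersections with the groups $O^{2'}(P_j)$, where $P_j$ is the preimage of $\ov P_j$. The only exception is {\rm type $A_6$}: the factors are $A_6$ or $3A_6$, and the stabilizer in $R$ of a factor induces inner automorphisms on it. In type $A_6$ we put $r=4$.
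\end{enumerate}
In rank one and in type $A_6$ the following also holds.
\begin{enumerate}
\item[(3)] $\ov R$ contains commuting subgroups $U_i$ of order $r$, permuted transitively by $R$. Every offender $A\le\ov R$ is a product of some of them, and $|Y:C_Y(A)|=|A|$. Each $U_i$ is Sylow in a subgroup $S_i\cong SL_2(r)$ centralized by the other $U_j$. The module $Y_i=[Y,S_i]$ is natural modulo its fixed points. In type $A_6$ there are two choices for $S_i$, and in $3A_6$ their Sylow normalizers generate a group containing the center.
\end{enumerate}
\end{proposition}

\begin{proof}
Irreducibility gives $\ov R\cap O_2(\ov P)=1$, so $O_2(\ov P)=1$ by Theorem~\ref{foote}. The factors, their modules and the offenders are listed in \cite{MS12}. The factors have order $3$, or are alternating, or $3A_6$, or of Lie type in characteristic $2$. Neither $Sz(q)$ nor $U_3(q)$ occurs, so $R$ is Sylow by Theorem~\ref{foote}.

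In Lie type, no listed module admits a graph automorphism of a group of rank $2$. So the minimal $R$-invariant parabolic subgroups are proper, and (2) follows from the Steinberg presentation. For alternating groups use the intransitive and imprimitive overgroups of a Sylow subgroup. The only exceptional multipliers of odd order are those of $A_6$ and $A_7$, and $3A_6$ has odd index in $3A_7$.

For the last assertion, induce a faithful linear character of the center from $3\times A_5$ to $3A_6$, taking it trivial on $A_5$. The result has degree $6$ and contains a vector fixed by $A_5$, so it is irreducible. By Mackey's criterion, the two subgroups $A_5$ containing $U_i$ meet $3\times A_4$ in different complements to the center.
\end{proof}

\begin{lemma}[Baumann's argument]\label{baum}
In the situation of Proposition~\ref{ff}(3), suppose that $Y\le\Omega_1Z(Q_P)$ and that $J=J(R)$ acts nontrivially on $Y$. Put $Z_0=\Omega_1Z(J)$, $B=B(R)$, $Y_0=YZ_0$ and $Q_0=C_R(Y_0)$. Then:
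\begin{itemize}
\item $\ov J=\ov B=\prod U_i$ and $Y_0\le J$;
\item $[Y_0,L]\le Y$ and $[Q_P,L]\le Q_0=Q_P\cap B$;
\item $B$ is Sylow in its normal closure in the preimage of $S_i\ov B$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A\in\A(R)$ with $A\nle Q_P$. By (3), $(A\cap Q_P)Y\in\A(R)$. So $Y_0\le (A\cap Q_P)Y$, whence $[Y_0,A]\le Y$ and $[Y_0,L]\le Y$. The normal subgroup $[Y_0,Q_P]$ lies in $Z_0$, so it is centralized by $J$ and hence by $L$. The three subgroups lemma gives $[Q_P,L]\le Q_0$. As $B$ centralizes $C_Y(J)$, we have $\ov B=\ov J$. Finally $Q_P/Q_0$ is centralized by $LB$ and meets $B/Q_0$ trivially, and the last claim follows by transfer.
\end{proof}

\begin{theorem}[\cite{Bau79,Nil79,Ste86}]\label{bns}
Let $P$ be a finite group with $C_P(O_2(P))\le O_2(P)$, such that $P/O_2(P)$ modulo its Frattini subgroup is $SL_2(2^k)$. If no nontrivial characteristic subgroup of a Sylow $2$-subgroup is normal in $P$, then $P$ has only one noncentral chief factor in $O_2(P)$.
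\end{theorem}

\section{The Proofs of the Main Theorems}

\subsection{Critical subgroups}\label{crit}\

Theorems~\ref{rho} and \ref{kernel} are both proved by descending through the objects. A first failure has the same shape in both, and we describe it here.

Let $\Lambda<T$ be normal in $G$, and put $\Lambda^+/\Lambda=\Omega_1Z(T/\Lambda)$. Let $\L_\Lambda$ consist of the elements that normalize $\Lambda$ and act on it as some element of $G$ does. It is a locality on the objects containing $\Lambda$. In this subsection we work in $\L_\Lambda$, and we compute $J$, $B$, centers, centralizers and chief factors modulo $\Lambda$. If $P=\gp{R^P}$, then $O^2(P)$ centralizes $\Lambda$, so its elements of odd order act faithfully on $Q_P/\Lambda$.

Order the triples $\pi(U)=(d(U),|J(U)|,|B(U)|)$ lexicographically. If $U\le U'$ then $\pi(U)\le\pi(U')$, with equality only if $B(U)=B(U')$. For a local subgroup, $\pi$ refers to its $T$-part.

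Suppose we are given a proper subset $\Delta_0\ni T$ of the objects, closed under conjugation and overgroups. Suppose also that the local subgroups with $T$-part in $\Delta_0$ are divided into {\it good} and {\it bad} ones, as follows.
\begin{enumerate}
\item[(G1)] Goodness is invariant under conjugation, and passes to subgroups with $T$-part in $\Delta_0$.
\item[(G2)] Those that contain $G$ or lie in $\L_{\Lambda^+}$ are good.
\item[(G3)] If $U\notin\Delta_0$ is fully normalized, and all proper overgroups of its conjugates lie in $\Delta_0$, then $N(U)$ is bad.
\item[(G4)] A group minimal among the bad ones with a given $T$-part is irreducible.
\end{enumerate}
Choose a bad $P$ with $T$-part $R$ so that $(\pi(R),|R|)$ is maximal, and then so that $P$ is minimal. We call $P$ {\it critical}, and put $L=O^2(P)$, $J=J(R)$ and $B=B(R)$. A local subgroup is {\it high} if it lies in one that contains $G$ or has $\pi>\pi(R)$.

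\begin{lemma}\label{crit1}
Every object $U$ with $\pi(U)\ge\pi(R)$ lies in $\Delta_0$, and high subgroups with such a $T$-part are good. The group $Y=\gp{(\Lambda^+)^P}/\Lambda$ is an $\FF_2P$-module with $C_R(Y)=Q_P$, and $J$ acts nontrivially on it.
\end{lemma}

\begin{proof}
Let $U$ be any object. We claim that $N(U)$ lies in a local subgroup that contains $G$ or has $\pi>\pi(U)$. If $B(U)$ is an object, take $N(B(U))$. Otherwise take $N(U)$ itself: the group $D$ of Lemma~\ref{object}, for $C=B(U)$, has $\pi(UD)>\pi(U)$.

Now take $U\notin\Delta_0$ with $(\pi(U),|U|)$ maximal. The claim, with (G1)--(G3), gives $\pi(U)<\pi(R)$. The first sentence follows.

By maximality,
\begin{equation}\label{max}
N_T(C)=R\quad\text{for every object } C\nor P .
\end{equation}
So $\Lambda^+\le R$, and then $\Lambda^+\le Q_P$. By (G2), $L$ acts nontrivially on $Y$, so $C_R(Y)=Q_P$. If $J$ centralized $Y$, then $B\le Q_P$ would be normal in $P$. By Lemma~\ref{object} and (\ref{max}) it would be an object, and $P\le N(B)$ would be high.
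\end{proof}

Thus Proposition~\ref{ff} applies. For the rest of this subsection assume that $P$ has rank one or type $A_6$, and use the notation of Lemma~\ref{baum}. By Lemma~\ref{object} and (\ref{max}), $Q_0$ is an object and $Q_0=C_T(Y_0)$.

Fix $i$ and $S_i$. Put $Y_1=Y_iZ_0$ and $Q_1=C_B(Y_1)$. Let $P_1$ be the normal closure of $B$ in the normalizer of $Q_1$ in the preimage of $S_i\ov B$, and put $L_1=O^2(P_1)$. Then $B$ is Sylow in $P_1$, the group $P_1$ induces $SL_2(r)$ on $Y_1$, and $|Y_1:Z_0|=r$.

\begin{lemma}\label{block}
Either $P_1$ is high, or $P_1$ is a {\rm block}, meaning that:
\begin{itemize}
\item $P_1/Q_1\cong SL_2(r)$, $[Q_1,L_1]\le Y_1$ and $C_T(Y_1)=Q_1$;
\item some $N(B)$-conjugate $Y_1'$ of $Y_1$ is not contained in $Q_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $P_1$ is not high. An element of $N_T(Q_1)-B$ that normalizes $B$ and centralizes $Z_0$ would make $N(Q_1)$ high. So there is no such element, and in particular $C_T(Y_1)=Q_1$.

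Consider the tree of $P_1*_BN(B)$. At each vertex $\alpha$ of type $P_1$ let $Y_\alpha$ and $Q_\alpha$ be the conjugates of $Y_1$ and $Q_1$. At each vertex $\beta$ of the other type let $B_\beta$ be the conjugate of $B$, and put $V_\beta=\gp{Y_\alpha: d(\alpha,\beta)=1}$.

Suppose every $Y_\alpha$ lies in every $Q_{\alpha'}$. Then they generate a subgroup $C$ such that $CC_B(C)$ is normal in $P_1$ and in $N(B)$. By Lemma~\ref{object} and the first paragraph this is an object, so $P_1$ is high. Hence there is a pair $(\alpha,\alpha')$ with $Y_\alpha\nle Q_{\alpha'}$. Call such a pair critical if its distance $b$ is minimal. Each of $Y_\alpha$, $Y_{\alpha'}$ then induces a Sylow subgroup of $SL_2(r)$ on the other.

If $b=2$ we obtain $Y_1'\nor B$ with $[Q_1,Y_1']\le[Y_1,Y_1']\le Y_1$, and the lemma follows. So assume $b\ge4$, and put $W=\gp{Y_\delta:d(\alpha,\delta)\le2}$.

The group $W\cap Q_{\alpha'-2}$ has index at most $r$ in $W$, and $Y_{\alpha'}$ centralizes it modulo $Y_\alpha$. Also $L_1$ does not centralize $W/Y_\alpha$, for otherwise $V_{\alpha+1}$ would be normal in both vertex groups. So $W/Y_\alpha$ has exactly one noncentral chief factor, and $Y_{\alpha'}$ is an offender on it. Hence $P_1$ induces $SL_2(r)$ on that factor.

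Choose $P_2$ with $B\le P_2\le P_1$, minimal subject to inducing $SL_2(r)$ on both this factor and $Y_1$. For $r>2$ it is a minimal supplement to $C_{P_1}(Y_1)$. For $r=2$ the group $P_2/Q_1$ is dihedral of order $2\cdot3^k$.

Let $C$ be the largest subgroup of $B$ normal in $P_2$ and $N(B)$. If $O^2(P_2)$ centralized $C$, then $P_2/C$ would contradict Theorem~\ref{bns}. So $C_B(C)\le C$, and $Y_1\le C$. Consequently no orbit of $\gp{P_2,N(B)}$ on the base vertex contains a critical pair.

Take $(\alpha,\alpha+1)$ as the base edge, and choose $\beta\in(\alpha+1)^{P_2}$ with $P_2=\gp{Y_{\alpha'},B_\beta}$. If $V_\beta\le Q_{\alpha'-2}$, then $[V_\beta,Y_{\alpha'}]\le Y_\alpha$. In that case $V_\beta$ is normal in $P_2C_{P_1}(W/Y_\alpha)=P_1$, which is false. So some neighbor $\alpha-2$ of $\beta$ gives a critical pair $(\alpha-2,\alpha'-2)$. The edge $(\alpha-2,\beta)$ is conjugate to the base edge under $\gp{P_2,N(B)}$. Repeating this $b/2$ times produces a critical pair $(\alpha-b,\alpha)$ in the forbidden orbit.
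\end{proof}

Assume now that $P_1$ is a block, and put $I=Y_1Y_1'$. Then $B=IC_B(I)$. The group $\Phi(Q_1)$ centralizes $L_1$, since $Q_1$ centralizes both $O_2(L_1)$ and $L_1/O_2(L_1)$.

\begin{lemma}\label{pairs}
Every $\Aut(J)$-conjugate of $Y_1$ either centralizes $I$ or equals $Y_1$ or $Y_1'$. So these conjugates fall into mutually commuting pairs, and distinct pairs generate groups with distinct derived subgroups.
\end{lemma}

\begin{proof}
Let $x=uc$ lie in such a conjugate, with $u\in I-Z_0$ and $c\in C_J(I)$. Then $x$ is an involution with $r$ conjugates in $J$. Already $[u,I]$ has order $r$ modulo $C_J(L_1)$, while $\Phi(C_J(I))\le C_J(L_1)$. Hence $c\in Z(J)$ and $c^2=1$, so $x\in Y_1\cup Y_1'$. The last assertion holds because $[I,I]\nle C_J(L_1)$.
\end{proof}

\begin{lemma}\label{torus}
Let $P_1$ be a block with $r>2$, and let $y$ generate a complement to $B$ in $N_{P_1}(B)$. Then $J=J(T)$. Moreover $y$ lies in a normal subgroup $\mathcal Y$ of a local subgroup $M\ge G$, such that $J\nor M$ and $\mathcal Y\le\O_T(M)$.
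\end{lemma}

\begin{proof}
Since $L_1$ centralizes $Q_P/Y_0$, so does $L$. Hence $C_P(Y)=Q_P$. Let $K_1\ge L_1$ be $O^2$ of the preimage of the factor of $\ov L$ containing $S_i$. Put $V=O_2(K_1)$ and $\ov V=V/C_V(K_1)$, so that $Y_1=VZ_0$.

Let $R_0$ be the kernel of the action of $N_T(J)$ on the set $\mathcal V$ of its conjugates of $Y_1$. It normalizes $Q_0=C_T(Y_0)$, so $R_0\le R$ by (\ref{max}). Thus $R_0$ normalizes every $N_T(J)$-conjugate of $K_1$.

Let $A\le N_T(J)$ be elementary abelian with $A_0=A\cap R_0\ne A$. We shall find a larger elementary abelian subgroup in $R$. This gives $J(N_T(J))=J$, and so $J=J(T)$.

List the orbits $\omega$ of length greater than $1$ of $A$ on $\mathcal V$. If two distinct orbits consist of partners of each other, keep only one of them. Then $|A:A_0|\le\prod|\omega|$. For each $\omega$, take one member of $\omega$ from each pair that it meets, together with corresponding conjugates $V_j$ of $V$, chosen conjugate under $A$. Let $N$ be the product of all these $V_j$. It is elementary abelian, and it maps onto the direct product of the $\ov V_j$.

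The group $\ov A_\omega=A_0/C_{A_0}(V_j)$ depends only on $\omega$. It suffices to show that the projection of $N\cap A$ to $\prod_{j\in\omega}\ov V_j$ has index greater than $|\omega||\ov A_\omega|$. For then $|C_{A_0}(N)N|>|A|$.

Suppose $\omega$ contains no pair, and let $|\omega|=k\geq 2$. The first coordinate of an element of $N\cap A$ is fixed by $A_0$, and it determines the others modulo $Z_0$. There are no over-offenders on $\ov V$. So the index is at least $|\ov A_\omega|r^{k-1}>|\ov A_\omega|k$.

Suppose $\omega$ consists of $k$ pairs, and let $a\in A$ interchange, say, $Y_1$ and $Y_1'$. We claim that no $e\in A_0$ acts on $V$ as an element $v'\in V^a-Z_0$. Otherwise put $v=v'^a$. Then $c=evv'$ centralizes $VV^a$, so $c^2=[v,v']$. But $c^2$ centralizes $K_1$ and $[v,v']$ does not. This proves the claim. Hence $|\ov A_\omega|\le2$, and $\ov A_\omega$ acts faithfully on $C_{\ov V}(U_i)$. All coordinates of an element of $N\cap A$ lie in $Z_0$. So the index is at least $|\ov A_\omega|r^k>|\ov A_\omega|\cdot2k$. Thus $J=J(T)$.

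Now $C_T(J)\le Q_0\le B$ and $[B,y]\le I\le J$. So $y$ lies in the local subgroup $M=N(JC_T(J))\ge G$. Put $\mathcal Y=\gp{y^M}$. It normalizes every $\Aut(J)$-conjugate of $Y_1$.

The module $[Y_1,L_1]$ is a quotient of the $3$-dimensional orthogonal module for $SL_2(r)$. So the bilinear forms on $Y_1/Z_0\times Y_1'/Z_0$ obtained from commutation are
$$\operatorname{Tr}(ass'+bs\sqrt{s'}),$$
with $a\in\FF_r$ and $b$ in a fixed subgroup of $\FF_r$. Such a form is nondegenerate precisely when exactly one of $a,b$ is nonzero. An automorphism of odd order therefore preserves the set of forms with $b=0$. It acts through $(\FF_r^\times\times\FF_r^\times)\rtimes\Aut(\FF_r)$, in which the elements of odd order form a subgroup. Thus $\mathcal Y$ induces a group of odd order on $I/Z_0$, and likewise for each pair. The kernel $E$ of all these actions stabilizes a normal series of $JC_T(J)$. So $E$ is a normal Sylow $2$-subgroup of $\mathcal Y$.

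The group $E$ normalizes $Y_0$, so it lies in $M_0=N(Q_0)$, whose $T$-part is $R$. Suppose $L_1$ projects nontrivially on a component of $M_0$, over $\FF_q$ say. Then $r\le q$, and an element of $Y_1'-Z_0$ has at least $q^2$ conjugates under $Q_0$ by Lemma~\ref{mod}. But it has at most $r$. So $L_1\le\O_R(M_0)$, and $[E,y]\le T$. Hence $\mathcal Y/(E\cap T)$ has a central Sylow $2$-subgroup. Being generated by elements of odd order, it has odd order.
\end{proof}

\subsection{The Proof of Theorem~\ref{rho}}\

We construct the extension $\rho$ on $\L_\Lambda$ by downward induction on $\Lambda$, starting from $\L_T=G$. By Alperin's fusion theorem and (\ref{frat}), a homomorphism trivial on $T$ is determined by its restriction to $G$. So all our extensions agree where they overlap.

For $f\in\L_\Lambda$ let $T_f=\{t\in T:t^f\in T\}$. Choose $\Delta_0$ maximal such that $\rho$ exists on the elements $f$ with $T_f\in\Delta_0$, and suppose $\Delta_0$ omits some object. Call a local subgroup $M$ with $T$-part $R\in\Delta_0$ {\it good} if $\rho$ is trivial on $N_M(R)\cap\gp{R^M}$. We verify (G1)--(G4).

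If $M$ is good, there is a unique homomorphism $\rho_M$ on $M$ that is trivial on $R$ and agrees with $\rho$ on $N_M(R)$. By Alperin's theorem in $M$, it agrees with $\rho$ on each $f\in M$ with $R\cap R^f\in\Delta_0$. This gives (G1).

If $M\ge G$, then $G\cap\gp{T^M}$ lies in the product of $G\cap\O_T(M)$ and the groups $N_{H_i}(T)$, hence in $G_0$. With the induction hypothesis this gives (G2).

Let $U$ be as in (G3), and suppose $N(U)$ is good. For each conjugate $U'$ of $U$ choose $f_{U'}$ conjugating $U'$ to $U$ and defined on $N_T(U')$. If $g$ conjugates $U'$ to $U''$, put
$$\rho(g)=\rho(f_{U'})\,\rho_{N(U)}(f_{U'}^{-1}gf_{U''})\,\rho(f_{U''})^{-1}.$$
This agrees with the old value when $T_g>U'$. So it extends $\rho$ to a larger set of objects, a contradiction.

Finally, suppose $M=AM_1$ with $A\nor M$, where $AR$ and $M_1$ have $T$-part $R$ and are generated by conjugates of $R$. Then $N_M(R)=N_{AR}(R)N_{M_1}(R)$. So $M$ is good if $AR$ and $M_1$ are. With (\ref{frat}) this gives (G4).

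Let $P$ be critical, and put $O=C_P(Y)/Q_P$. We use the following remark, in which $R_1$ is $R$ or $B$. Let $A\le P$ be generated by good subgroups $A_j=\gp{R_1^{A_j}}$ with $T$-part $R_1$, each covering $[O,A_j]$. Then $[O,A]$ is the product of the $R_1$-invariant normal subgroups $[O,A_j]$ of $O$. By coprime action, $\rho$ is trivial on $C_{[O,A]}(R_1)$.

Suppose $P$ has higher rank and is not of type $A_6$. Take $R_1=R$ and $A_j=\gp{R^{P_j}}$, where $P_j$ is the preimage of $\ov P_j$. These are good by minimality. The remark and Proposition~\ref{ff}(2) show that $P$ is good.

In the remaining cases each group $P_1$ of Section~\ref{crit} is good. This is clear if it is high, or if it is a block with $r=2$. Otherwise, in the notation of Lemma~\ref{torus}, $\mathcal YT=\gp{T^{\mathcal YT}}(\mathcal YT\cap G)$ and $\mathcal YT\cap G\le G_0$. So $\rho(y)=\rho_M(y)=1$.

Take $R_1=B$, and let the $A_j$ be the normal closures of $B$ in the groups $C_P(Y)P_1$, for all choices of $i$ and $S_i$. By (\ref{frat}), $A_j=\gp{Q_1^{A_j}}P_1$. Here $\gp{Q_1^{A_j}}B$ lies in $\L_{\Lambda^+}$, so $A_j$ is good. The $A_j$ generate $A=\gp{B^P}$, and $P=AR$. By Proposition~\ref{ff}(3), an element of odd order in $N_P(R)$ is congruent modulo $[O,A]$ to a product of elements of the groups $N_{P_1}(B)$. By the remark, $P$ is good. This contradiction proves Theorem~\ref{rho}. \qed

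\subsection{The Proof of Theorem~\ref{kernel}}\

Take a counterexample with $|T|$ minimal. Let $H$ be an exceptional subgroup with $T$-part $T$ and kernel $Q$. A morphism $\phi:A\to T$ with $A\le T$ is {\it stable} if $(A\cap Q)\phi=A\phi\cap Q$. A local subgroup is stable if its fusion is.

Three observations are used without comment. A stable group $P=\gp{R^P}$ centralizes $Q_P/(Q\cap Q_P)$, because $R$ does. A group $P=LR$ with $L\nor P$ and $L\cap R\le Q$ is stable. Every local subgroup containing $H$ is stable by hypothesis, so $G$ is stable by Lemma~\ref{push}(1).

\begin{lemma}\label{trivial}
If $M\ge G$ is a local subgroup, then $G\cap\O_T(M)$ centralizes $T/Q$.
\end{lemma}

\begin{proof}
In a local subgroup containing $H$ and $G$, the group $G$ acts on $X$ and normalizes $\Sigma$. The normal subgroup $G\cap\O_T(M)$ of $G$ has its Sylow $2$-subgroup in $T$. So it centralizes $\Sigma/Z_X$, and therefore also $Z_X$, which consists of squares.
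\end{proof}

\begin{lemma}\label{TI}
Let $z\ne1$ lie in an abelian normal subgroup $Z^\flat$ of $T$ centralized by $K$. Let $\psi:C_T(z)\to T$ be a morphism with $z\psi$ fully centralized. Then $C_\L(z\psi)$ has an exceptional subgroup with $T$-part $C_T(z\psi)$ whose kernel $Q'$ is strongly closed in $C_\F(z\psi)$ and satisfies $C_Q(z)\psi=C_T(z)\psi\cap Q'$.

In particular, every morphism between subgroups of $C_T(z)$ that fixes $z$ is stable.
\end{lemma}

\begin{proof}
The group $C_Q(Z^\flat)$ is normal and self-centralizing in $T$, so it is an object. Hence $KC_Q(z)$ is an exceptional subgroup with kernel $C_Q(z)$. Conjugate it by an element inducing $\psi$, and apply Lemma~\ref{push}(3) in $C_\L(z\psi)$. The resulting kernel $Q'$ is strongly closed by induction, applied to $C_\L(z\psi)/\gp{z\psi}$.
\end{proof}

\begin{lemma}\label{ffstable}
Let $P$ be as in Proposition~\ref{ff}. Suppose $P$ is unstable, but every proper subgroup containing $R$ is stable. Then $P$ has rank one, $[Q_P,L]\nle Q$, and $P_0$ is the only maximal subgroup containing $R$.
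\end{lemma}

\begin{proof}
In higher rank $P$ is generated by stable subgroups, so $[Q_P,P]\le Q$. By Proposition~\ref{ff}(2), $Q\cap L$ covers a Sylow subgroup of $\ov L$. By Gasch\"utz's theorem $L\cap Q_P$ lies in $[Q_P,L]\Phi(L\cap R)$. So $L\cap R\le Q$, and $P$ is stable.

In rank one, suppose $[Q_P,L]\le Q$. Then $P/(Q\cap Q_P)$ is a central extension of $P/Q_P$. So $P_0$ controls its fusion, and again $P$ is stable. Hence $Q\cap Q_P$ is not normal in $P$, although every proper overgroup of $R$ normalizes it.
\end{proof}

\begin{lemma}\label{common}
Let $P$ be irreducible with $T$-part $T$, and put $L=O^2(P)$. If a nontrivial subgroup of $T$ is normal in both $H$ and $P$, then $P$ is stable.
\end{lemma}

\begin{proof}
Let $C$ be the largest such subgroup. If $K$ and $L$ both centralize $C$, apply Lemma~\ref{TI} to an element of $C\cap Z(T)$. If neither does, then $C_T(C)\le Q\cap Q_P$ is normal in both groups. So $C$ is an object, and $P$ lies in the stable group $N(C)$. If only $L$ does, then $L\cap T\le C_T(C)\le Q$.

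Suppose only $K$ does. Then $R_1=CC_T(C)$ is normal in $P$ and is the $T$-part of $KR_1$. Lemma~\ref{push}(1) gives a characteristic subgroup of $R_1$ that $K$ normalizes and does not centralize. This contradicts the choice of $C$.
\end{proof}

\begin{proposition}\label{parabolic}
Every local subgroup $M\ge G$ is stable, for every choice of $H$.
\end{proposition}

The proof occupies Lemmas~\ref{caseI} to \ref{even}. Suppose the proposition fails. If $N(B(T))$ is unstable for some $H$, take $M=N(B(T))$.

Put $T_0=T\cap\O_T(M)$. We claim that $\O_T(M)T$ or one of the exceptional subgroups $H_i\le M$ is unstable. Otherwise $Q\cap T_0$ is normal in $N_M(T_0)$, which is generated by $G$, the $H_i$ and a subgroup of $\O_T(M)$. The quotient $T/(Q\cap T_0)$ is abelian and strongly closed, so $G$ controls its fusion. Then $M$ is stable by (\ref{frat}).

So there is an unstable irreducible $P\geq T$ that is either exceptional, or minimal among the unstable overgroups of $T$ in $\O_T(M)T$. Put $L=O^2(P)$. By Lemma~\ref{common}, no nontrivial subgroup of $T$ is normal in both $H$ and $P$. By Lemmas~\ref{mod} and \ref{ffstable}, an elementary abelian subgroup $A$ of $T/Q_P$ satisfies $|\Xi:C_\Xi(A)|\ge|A|$ on each noncentral $2$-chief factor $\Xi$ of $P$. Equality with $A\ne1$ forces $P$ to have rank one. Put $Q^*=\bigcap_{g\in P}(Q\cap Q_P)^g$. We record one more fact.
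\begin{equation}\label{st}
\begin{gathered}
\text{If $P$ has rank one and $r>2$, then $U_i$ is not quadratic}\\
\text{on some chief factor of $P$ in $Q_P/Q^*$.}
\end{gathered}
\end{equation}
Indeed, $P_0$ centralizes $Q_P/(Q\cap Q_P)$ by stability and Lemma~\ref{trivial}. So the dual of $Q_P/Q^*$ is a sum of quotients of the permutation module on $P/P_0$, and $L$ acts nontrivially on it. The nontrivial $\ov L$-constituents of that permutation module are tensor products of Steinberg modules. On each of them some $U_i$ acts freely.

We use the tree of $H*_TP$. Write $T_e$ for the stabilizer of an edge $e$, and $Q_\delta$ for the conjugate of $Q$ or $Q_P$ at a vertex $\delta$. Other normal subgroups of $H$ and $P$ are indexed likewise. If a subgroup fixes two edges, its two identifications with subgroups of $T$ differ by a morphism of $\F$.

\begin{lemma}\label{caseI}
$K$ centralizes $\Omega_1Z(Q)$, and $P$ is not exceptional.
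\end{lemma}

\begin{proof}
Suppose $K$ does not centralize $\Omega_1Z(Q)$. Let $V\le\Omega_1Z(Q)$ be minimal among the normal subgroups of $H$ not centralized by $K$. By Lemma~\ref{mod}, for $A\le T$ with $A\nle Q$,
\begin{equation}\label{ratio}
|V:C_V(A)|\ge q^2\ge|A:C_A(V)|^2 .
\end{equation}
So $B(T)\le Q$, and $J(T)\nor H$.

First, $L$ centralizes $\Omega_1Z(Q_P)$. Otherwise $J(T)$, which is not normal in $P$, acts nontrivially on it. Lemma~\ref{baum} then gives $[Q_P,L]\le B(T)\le Q$, against Lemma~\ref{ffstable}.

Next, $[Q_P,L]\nle Q$. Otherwise $W=\gp{V^P}$ centralizes $[Q_P,L]$, and $L$ acts nontrivially on $[W,L]\le Z([Q_P,L])$. By the $A\times B$ lemma, $L$ acts nontrivially on $\Omega_1Z(Q_P)$.

We also need a count. Suppose $P$ has rank one with $r=2$, and let $\Xi$ be a module with $c$ noncentral factors, all natural. Each of these has just one nonzero $T$-fixed vector. Applying the trace from $T$ to $P$ gives
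\begin{equation}\label{fixed}
|C_\Xi(T):C_\Xi(P)|\le2^c .
\end{equation}

Let $b$ be the least distance with $V_\alpha\nle Q_{\alpha'}$. If $b$ is even, $V_\alpha$ and $V_{\alpha'}$ act nontrivially on each other, against (\ref{ratio}).

Suppose $b=1$. Let $m=|V:V\cap Q_P|$, and let $c$ be the number of noncentral chief factors of $P$ in $Q_P$. Then $m^c\le|Q_P:C_{Q_P}(V)|\le q$. Since $[Q_P,L]\le\gp{(V\cap Q_P)^P}$, some $A=V^g\cap Q_P$ is not in $Q$. It centralizes a subgroup of index at most $q$ in $V\cap Q_P$. So $q^2\le mq$ by (\ref{ratio}). Hence $m=q$, $c=1$, and $V$ is an offender on the noncentral factor. By (\ref{st}), $r=2$. Now $[Q_P,L]$ covers $T/Q$, so it has $q$ homomorphisms to $\FF_2$ fixed by $T$. It has no nontrivial one fixed by $P$. This contradicts (\ref{fixed}).

Suppose $b\ge3$ is odd, and put $\beta=\alpha+1$. The groups $W_\beta$ and $W_{\alpha'}$ are abelian and normalize each other. Put
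$$m=|W_\beta:W_\beta\cap Q_{\alpha'}|>1,\qquad A=W_{\alpha'}\cap Q_\beta,\qquad a=|A:C_A(W_\beta)|,$$
and define $m'$ and $a'$ symmetrically. Then $|W_\beta:C_{W_\beta}(W_{\alpha'})|=ma'$.

Apply (\ref{ratio}) in turn to the conjugates of $V$ that generate $W_\beta$, each time replacing $A$ by the centralizer of the previous ones. This gives $a^2\le ma'$, and likewise $a'^2\le m'a$. So $aa'\le mm'$. If $W$ has $c$ noncentral chief factors, then $m^c\le m'a$ and $m'^c\le ma'$. Therefore $c\le2$.

Suppose $c=1$. Since $W\ne V[W,Q_P]$, the group $L$ centralizes $[W,Q_P]$. Put $N=[Q_P,L]$, and choose a $T$-invariant subgroup of index $2$ in $[W,N]\ne1$. Commutation gives a nonzero $P$-invariant pairing $W\times N\to\FF_2$. As $N=[N,L]$, the radical of this pairing in $W$ has no noncentral factor. So the radical is centralized by $L$, and hence by $N$. It meets $V$ in a subgroup of index at most $|N:N\cap Q|\le q$. This contradicts (\ref{ratio}).

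So $c=2$, and all the inequalities are equalities. Thus $W_\beta$ is an offender on both noncentral factors of $W_{\alpha'}$, which are therefore natural. Equality in (\ref{ratio}) shows that $V/C_V(K)$ is natural and $[V,T]\le C_V(T)$.

The group $C_V(T)\le\Omega_1Z(Q_P)$ is centralized by $P$. So $Q_P/Q^*=Q_P/C_{Q_P}(W)$ embeds in $\operatorname{Hom}(W/C_V(T),C_V(T))$, and its noncentral factors are natural. By (\ref{st}), $r=2$. By (\ref{fixed}), applied to $W/C_V(T)$, the group $L$ centralizes a subgroup of index at most $4$ in $V$. So does $[Q_P,L]$, against (\ref{ratio}).

This proves the first assertion. If $P$ is exceptional, the argument used only that $H$ and $P$ have no common normal subgroup. So it applies with their roles interchanged, and then $\Omega_1Z(T)$ is normal in both.
\end{proof}

Now put $Y=\gp{\Omega_1Z(T)^P}$, $W=\gp{Y^H}$ and $Z^*=C_Y(K)\ge\Omega_1Z(T)$. By Lemma~\ref{TI}, $C_Y(L)=1$. Hence $Y=[Y,L]$ and $C_T(Y)=Q_P$. So $Y$ lies in the normal subgroup
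$$Y_M=[\gp{\Omega_1Z(T)^M},O^2(\O_T(M))]$$
of $M$. By Lemma~\ref{tate}(2), $Y_M$ lies in the kernel of every exceptional subgroup containing $T$. In particular $W\le Q$.

By Lemma~\ref{caseI} and the $A\times B$ lemma,
\begin{equation}\label{nc}
[Q,K]\text{ does not centralize }W.
\end{equation}

When $P$ has rank one, write $Z_i=[Y,U_i]$ and $Y_J=\prod Z_i$. The preimage of $S_i$ generates $P$ together with $T$, so it does not normalize $Q\cap Q_P$. By Lemma~\ref{TI},
\begin{equation}\label{support}
C_{Z^*}(S_i)=1\quad\text{for every }i .
\end{equation}
In particular, if some $Z_i$ lies in $Z^*$, then there is only one index $i$ and $Y$ is a natural $SL_2(r)$-module. In that case $Z^*=Z_1$: otherwise $[Q,K]$ centralizes $Y$, against (\ref{nc}).

\begin{lemma}\label{TI2}
If $\phi:Y\to T$ is a morphism and $Y\phi\cap Z^*\ne1$, then $Y\phi\le Q$.
\end{lemma}

\begin{proof}
Let $1\ne z\phi\in Z^*$. We have $Y\le B(T)$, and after conjugating in $P$ we may assume that $B(T)$ centralizes $z$. Both statements are clear if $J(T)$ centralizes $Y$. Otherwise they follow from Lemma~\ref{baum}, since every element of $Y$ is conjugate into $Y_J$.

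Apply Lemma~\ref{TI} to $z\phi$, obtaining $z^*=z\phi\psi$ and $Q'$. Choose a morphism $\psi_1:C_T(z)\to C_T(z^*)$ with $z\psi_1=z^*$. If $Y\phi\nle Q$, then $Y\psi_1\nle Q'$, since $Q'$ is strongly closed in $C_\F(z^*)$.

Lemma~\ref{push}(3) gives $\chi:C_T(z^*)\to T$ and an exceptional subgroup containing $T$ whose kernel $Q''$ does not contain $Y\psi_1\chi$. As $B(T)$ is weakly closed, $\psi_1\chi$ acts on $B(T)$ as an element of $N(B(T))$. If $M=N(B(T))$, then $Y\psi_1\chi\le Y_M\le Q''$. Otherwise $N(B(T))$ is stable with respect to $Q''$, and $Y\le Q''$. Both are contradictions.
\end{proof}

Let $b\ge2$ be the least distance with $Y_\beta\nle Q_\delta$, and let $\alpha=\beta+1$ be the next vertex on the path to $\delta$.

\begin{lemma}\label{odd}
$b$ is even.
\end{lemma}

\begin{proof}
Suppose $b$ is odd and write $\alpha'=\delta$. Then $W$ is abelian. Let $Y_*/Z^*$ be a $T$-invariant subgroup of order $2$ in $Y/Z^*$, and put $V=\gp{Y_*^H}$. Then $[V,Q]\le Z^*$, and $K$ acts nontrivially on $V$.

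Put $A=V_{\alpha'}\cap Q_\alpha$ and $Y^0=Y_\beta\cap Q_{\alpha'}$. These have index at most $q$ in $V_{\alpha'}$ and $Y_\beta$. By Lemma~\ref{TI2}, $[A,Y^0]\le Y_\beta\cap Z^*_{\alpha'}=1$. By Lemma~\ref{mod}, $|A:C_A(t)|\ge q$ for every $t\in Y_\beta-Y^0$. So $A$ is an offender on $Y_\beta$, and $P$ has rank one.

All these inequalities are now equalities, and $A/C_A(Y_\beta)$ acts semiregularly on $Y_\beta-Y^0$. Hence $A$ induces a single group $U_i$, with $r=q$. Also $Y_\beta$ covers $T_e/Q_{\alpha'}$ for the last edge $e$ of the path, and $V_{\alpha'}\nle Q_\alpha$.

The group $W_{\alpha'}\cap Q_\alpha$ centralizes $Z_i=[Y_\beta,A]$. So an element of $Y_i-Z_i$ centralizes a subgroup of index at most $q^2$ in $W_{\alpha'}$. Thus $W$ has only one noncentral chief factor. As $W\ne Y[W,Q]$, the group $K$ centralizes $[W,Q]$, which contains $Z_i$.

Therefore $Y$ is natural and $[W,Q]=[Y,Q]=Z^*=Z_1$ has order $q$. Neither $Q$ nor $K\cap T$ induces a nontrivial field automorphism, so $Z^*\le Z(T)$.

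Choose $1\ne z\in Z^*_\alpha=[Y_\beta,A]\le W_{\alpha'}$ and $t\in V_{\alpha'}-Q_\alpha$. Every element of $W_{\alpha'}$ has at most $q$ conjugates under $Q_{\alpha'}$, and $z$ is centralized by $Y_\beta$. So $C=C_{T_e}(\gp{z,t})$ has index at most $q^3$ in $T_e$.

Identifying an edge group at $\alpha$ with $T$ sends $z$ to some $z_0\in Z(T)$, and sends $t$ outside $Q$. By saturation there is a morphism $C\to T$ sending $z$ to $z_0$. By Lemma~\ref{TI} it too sends $t$ outside $Q$. Thus some element of $T-Q$ has at most $q^3$ conjugates in $T$.

But $H$ has a noncentral chief factor in $W$, and by (\ref{nc}) another in $Q/C_Q(W)$. By Lemma~\ref{mod}, every element of $T-Q$ has at least $q^4$ conjugates.
\end{proof}

\begin{lemma}\label{even}
$b$ is not even.
\end{lemma}

\begin{proof}
Write $\gamma=\delta$ and $\alpha'=\gamma-1$. Whenever two conjugates of $Y$ at distance at most $b$ fail to commute, one is an offender on the other. So $P$ has rank one, and both are offenders. In particular $Y_\gamma$ covers some $U_i$ at the edge $(\beta,\alpha)$. Then $Y_i$ covers some $U_j$ at $(\gamma,\alpha')$. Moreover $Z_i=Z_j$, and $Y_j\le Y_\gamma$ covers $U_i$.

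Choose $g$ in the preimage of $S_i$ with $S_i=\gp{U_i,U_i^g}$, and put $\alpha^-=\alpha^g$. Then $Y_j$ and $T_{(\beta,\alpha^-)}$ generate the stabilizer of $\beta$.

\smallskip\noindent{\bf Case $Y_J\nle Z^*$.}
Let $Y_*\le Y_J$ be minimal among the $T$-invariant subgroups not contained in $Z^*$, and put $V=\gp{Y_*^H}$. Then $[V,Q]=[Y_*,Q]\le Z^*\cap Y_J$. Offenders centralize $Y_J$. So $V_\epsilon$ centralizes $Y_\eta$ whenever $d(\epsilon,\eta)\le b-1$. Hence $V_{\alpha^-}\le Q_{\gamma-2}$ and $V_{\alpha'}\le Q_\beta$, and these two conjugates of $V$ normalize each other.

Suppose $t\in V_{\alpha^-}-Q_{\alpha'}$. By Lemma~\ref{mod}, $[V_{\alpha'}\cap Q_{\alpha^-},t]$ contains an element $z\ne1$. It lies in $V_{\alpha'}$, so it is centralized by $Y_\gamma$ and hence by $U_i$. It also lies in $(Z^*_\alpha\cap Y_J)^g$, so it is centralized by $U_i^g$. This contradicts (\ref{support}).

So $V_{\alpha^-}\le Q_{\alpha'}$. As $V_{\alpha^-}$ centralizes $Z_j$, we get $[V_{\alpha^-},Y_j]\le Z_j\le Y_\beta$. Therefore $VY\nor P$, and $[V,Q_P]\nor P$. If the latter is nontrivial it meets $Y$, and so contains the irreducible module $Y$. Then $Y_\beta\le V_\alpha\le Q_\gamma$, which is false. So $Q_P$ centralizes $V$. Thus $Q_P\le Q$, against Lemma~\ref{ffstable}.

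\smallskip\noindent{\bf Case $Y_J\le Z^*$.}
Here $Y$ is natural, $Z^*=Z_1$, and $[Y_\beta,Y_\gamma]=Z^*_\alpha=Z^*_{\alpha'}$.

Suppose $b\ge4$. If $W_{\alpha^-}\nle Q_{\gamma-2}$, then $Z^*_{\alpha^-}\le Y_{\gamma-2}$. In that case $Y_\gamma$ centralizes $Z^*_{\alpha^-}Z^*_\alpha=Y_\beta$, which is false. So the abelian group $W_{\alpha^-}$ lies in $Q_\alpha$ and fixes the edge $(\gamma-2,\alpha')$.

The morphism relating its identifications at $\alpha$ and $\alpha'$ normalizes $Z_1$. The stable group $P_0$ is transitive on the nonidentity elements of $Z_1$. So Lemma~\ref{TI} shows that this morphism is stable, and $W_{\alpha^-}\le Q_{\alpha'}$. Then $[W_{\alpha^-},Y_\gamma]\le Z^*_{\alpha'}\le W_{\alpha^-}$. Hence $W$ is normal in both $H$ and $P$, a contradiction.

So $b=2$. Then $W$ covers $U_1$, and $[Q_P,W,W]\le[W,W]=Z_1\le Y\le Q^*$. By (\ref{st}), $r=2$. Now $|T:Q_P|=2$ and $|[W,Q]|=2$, so every element of $W$ has at most $2q$ conjugates in $T$. Since $[Q_P,L]\le\gp{(W\cap Q_P)^P}$, some $t\in(W\cap Q_P)^g$ with $g\in P$ lies outside $Q$. Then $|T:C_T(t)|\le4q\le q^2$. This contradicts Lemma~\ref{tate}(1).
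\end{proof}

This proves Proposition~\ref{parabolic}. To finish the proof of Theorem~\ref{kernel}, choose $\Lambda$ maximal such that $\L_\Lambda$ induces an unstable morphism. Let $\Delta_0$ consist of the objects $U$ such that all morphisms of $\L_\Lambda$ on overgroups of conjugates of $U$ are stable. Let ``good'' mean stable. Conditions (G1)--(G4) hold by Proposition~\ref{parabolic}, Alperin's theorem and (\ref{frat}).

Let $P$ be critical, and use the notation and conventions of Section~\ref{crit}. By Lemma~\ref{ffstable}, $P$ has rank one, $P=\gp{L_1,R}$, and $[Q_P,L_1]\nle Q$. So $P_1$ is unstable. It is therefore a block, and $V=[Q_1,L_1]$ is not contained in $Q$.

Suppose $r>2$. By Proposition~\ref{parabolic} and Lemma~\ref{trivial}, the group $\mathcal YT$ of Lemma~\ref{torus} centralizes $J/(J\cap Q)$. So $[V,y]\le Q$. But $V\le[V,y]\Phi(B)$ by Gasch\"utz's theorem, a contradiction.

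Hence $r=2$, and $V$ is a four-group or a quaternion group of order $8$. Choose $t\in V-Q$ and $\tau\in Y_1'-Z_0$, and put $z=[t,\tau]$. Then $t\notin Z_0$. We may assume $Q_1$ is fully normalized. Put $R'=N_T(Q_1)=N_T(Y_1)$, and let $C^*$ be the centralizer of $t$ in $T$, modulo $\Lambda$. Since $P_1$ is not high, $J(R')=J$ and $B(R')=B$.

\begin{lemma}\label{two}
$N_T(C^*)=R'$, $|R':C^*|=2$, and $R'$ normalizes $L_1$. An element of $N_T(R')$ that centralizes $z$ modulo $\Lambda$ normalizes $\{Y_1,Y_1'\}$.
\end{lemma}

\begin{proof}
We have $J(C_{R'}(t))=J(Q_1)$ and $\Omega_1Z(J(Q_1))=Y_1$. So $N_T(C_{R'}(t))\le R'$, which gives $C^*=C_{R'}(t)$.

The image of $J$ in the group induced by $N(Q_1)$ on $Y_1$ is $\gp\tau$, and it is weakly closed. So two conjugates of $\tau$ that generate a $2$-group coincide. Write $Z_0=\gp z\times C$, where $C=C_{Y_1}(L_1)$. Let $\sigma$ be the $L_1$-conjugate of $\tau$ with $[Y_1,\sigma]=\gp t$.

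If $e\in R'$ and $t^e\in tC$, then $\sigma$ centralizes $[Y_1,\sigma^e]$. So $\sigma^e=\sigma$ and $t^e=t$. Since $t^{R'}\subseteq tC\cup(tC)^\tau$, we get $|R':C^*|=2$.

Let $y\in L_1$ have order $3$, and let $e\in C^*$. Then $y$ and $y^e$ act alike on $Q_1/Y_1$, $Y_1/\Lambda$ and $\Lambda$. The stability group $E$ of this series is a normal $2$-subgroup of $N(Q_1)$, and $[E,y]\le E\cap T\le Q_1$. So $e$ normalizes $Q_1\gp y$, and hence $L_1$. The last assertion follows from Lemma~\ref{pairs}.
\end{proof}

Suppose first that $K$ does not centralize $N=\Omega_1Z(Q)$. We claim $N\le R'$. If $N\nle C^*$, then some element of $N$ lies in $R'-C^*$. So $z\in N\Lambda$, and $N$ centralizes $z$ modulo $\Lambda$. Let $u\in N_N(R')$. Then $u$ normalizes $\{Y_1,Y_1'\}$, and $t^u$ commutes with $t$, so $u\in R'$. This proves the claim. Now $t^N\subseteq V$ has fewer than $q^2$ elements, against Lemma~\ref{mod}.

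So $K$ centralizes $\Omega_1Z(Q)$. By Lemma~\ref{TI}, $L_1$ centralizes no nonidentity element of $Z(T)$. Hence $\Lambda=1$ and $L_1\cong A_4$. Let $N\le Q$ be minimal among the normal subgroups of $H$ not centralized by $K$, and put $Z_N=C_N(K)\ne1$. Then $Z_N\le Z(N)$, and $\Phi(N)[N,Q]\le\Omega_1(Z_N)$. By Lemma~\ref{TI}, $C_{Z_N}(L_1)=1$.

Suppose $Z_N$ contains a four-group $Z_2$ normal in $T$. Since $[Z_2,t]\le Z(T)$, the group $Z_2$ normalizes $C^*$. So it lies in $R'$, and it embeds in $R'/C_{R'}(L_1)\cong D_8$. It follows that $Z_2$ centralizes $Z_0$, and so lies in $B=IC_B(I)$. Thus $Z_2$ centralizes exactly one of $Y_1$ and $Y_1'$, and $z\in[Z_2,T]\le Z(T)$. By Lemma~\ref{two}, $N_T(R')=R'$. Then $|T:C_T(t)|=2$, against Lemma~\ref{mod}.

Hence $\Omega_1(Z_N)=\gp{z_0}$ has order $2$. So $\ov N=N/\gp{z_0}$ is an $\FF_2[H/Q]$-module, and $|\ov{Z_N}|\le2$. Let $D$ be the centralizer of $t$ modulo $\gp{z_0}$. Either $D=C^*$, or $z_0=z$ and $D=R'$. In both cases $|N_T(D):D|\le2$ by Lemma~\ref{two}.

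The $D$-module $N/(N\cap D)$ is isomorphic to $[\ov N,t]$. So $T$ fixes at most one nonzero vector of $[\ov N,t]$. This module therefore embeds in the regular module of $T/Q\gp t$, an elementary abelian group of rank $n-1$. Its quotient $[N/Z_N,t]$ then has dimension at most $q/2$, with fixed space of dimension at most $n-1$. This contradicts Lemma~\ref{mod}(2), and completes the proof of Theorem~\ref{kernel}. \qed

\subsection{The Proofs of Theorem~\ref{main} and Corollaries~\ref{cor1} and \ref{cor2}}\

Let $T_1$ be a minimal nontrivial strongly closed subgroup. If $T_1$ is abelian it is normal in $\F$, so assume it is not. Since $\F/T_1=N_\F(T_1)/T_1$ (see \cite[Section II.5]{AKO11}), the group $T=T_1C_S(T_1)$ is strongly closed. Choose $\L$ by Lemma~\ref{exist}, and let $\L_1$ be the kernel of the homomorphism $\rho$ of Theorem~\ref{rho}.

The locality $\L_1$ satisfies Hypothesis~\ref{hyp} and contains all exceptional subgroups. Also $N_{\L_1}(T)=G_0$. By Lemma~\ref{untwist}, Theorem~\ref{kernel} applies to $\L_1$.

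Suppose $H\geq T$ is exceptional with kernel $Q$. Then $Q$ is strongly closed in $\L_1$. As $\L=\L_1G$, the group $\bigcap_{g\in G}Q^g$ is strongly closed in $\F$. It contains $[T_1,T_1]\ne1$, so it contains $T_1$. Hence $C_S(T_1)\nle Q$, and so $K$ centralizes $T_1$. But then a Sylow $2$-subgroup of $K$ is conjugate into $C_S(T_1)\le T$, which is impossible.

So no exceptional subgroup contains $T$. Thus $G_0/T$ has odd order, and $S\cap\L_1=T$. By \cite[Theorem A]{CH22}, every partial normal subgroup $\mathcal N$ of a linking locality gives a normal subsystem over $S\cap\mathcal N$. So $\F$ has a normal subsystem $\mathcal E$ over $T$.

Let $\mathcal E_1$ be the full subcategory of $\mathcal E$ on the subgroups of $T_1$. It is saturated because $T=T_1C_T(T_1)$. It is $\F$-invariant because every $\F$-automorphism of $T_1$ extends to $T$. So $\mathcal E_1$ is weakly normal in $\F$. By Craven's theorem \cite{Cra11}, $O^{2'}(\mathcal E_1)$ is then a normal subsystem of $\F$ over $T_1$. This proves Theorem~\ref{main}.

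Corollary~\ref{cor1} follows, since a normal subsystem over $S$ contains $O^{2'}(\F)$. By \cite{CCG}, the classifying space of $\F$ is $B\mathbb Z/2$-cellular if and only if $S$ is the only strongly closed subgroup containing $\Omega_1(S)$. This gives Corollary~\ref{cor2}. \qed

\section{Examples}

Minimality cannot be dropped from Theorem~\ref{main}. Let $V$ be a nontrivial irreducible $\FF_2$-module for $X=Sz(q)$ or $U_3(q)$, and let $\F$ be the fusion system of $V\rtimes X$. Then $T=VZ(\Sigma)$ is strongly closed. The normal subsystems of $\F$ correspond to the normal subgroups of $V\rtimes X$, so none of them has Sylow subgroup $T$. Here $V\rtimes X$ is exceptional, and the strongly closed subgroup supplied by Theorem~\ref{kernel} is $V$.

The groups ${}^2F_4(q)$ and $U_5(q)$, with $q>2$ a power of $2$, show why Proposition~\ref{parabolic} needs more than the local sections. Each has a parabolic subgroup with a section $Sz(q)$ or $U_3(q)$, and has no proper nontrivial strongly closed subgroup. Their amalgams resemble the configurations met in Lemmas~\ref{odd} and \ref{tate}(2) respectively. Our arguments exclude these by using that $T$ covers only the center of $\Sigma$.

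Finally, the prime $2$ is essential. Simple fusion systems with a proper nontrivial strongly closed subgroup are exhibited for all $p\ge5$ in \cite[Example 2.11]{COS17}. They have essential subgroups with automizer containing $SL_2(p)$ on a natural module. Lemma~\ref{pairs} has no analogue for these: an extraspecial group of order $p^3$ and exponent $p$ has $p+1$ maximal elementary abelian subgroups, whereas a Sylow $2$-subgroup of $SL_3(2^k)$ has two.

\begin{thebibliography}{MSW94}

\bibitem[Asc08]{Asc08} M.~Aschbacher. Normal subsystems of fusion systems. {\em Proc. London Math. Soc.} 97 (2008), 239--271.

\bibitem[Asc10]{Asc10} M.~Aschbacher. Generation of fusion systems of characteristic 2-type. {\em Invent. Math.} 180 (2010), 225--299.

\bibitem[AKO11]{AKO11} M.~Aschbacher, R.~Kessar and B.~Oliver. {\em Fusion Systems in Algebra and Topology}. Cambridge University Press, 2011.

\bibitem[Bau79]{Bau79} B.~Baumann. \"Uber endliche Gruppen mit einer zu $L_2(2^f)$ isomorphen Faktorgruppe. {\em Proc. Amer. Math. Soc.} 74 (1979), 215--222.

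\bibitem[vB]{vB} M.~van Beek. Exotic fusion systems related to sporadic simple groups. arXiv:2201.01790.

\bibitem[CCG]{CCG} G.~Carri\'on, N.~Castellana and A.~Gavira-Romero. Cellular approximations of fusion systems. arXiv:1603.05050.

\bibitem[Che13]{Che13} A.~Chermak. Fusion systems and localities. {\em Acta Math.} 211 (2013), 47--139.

\bibitem[CH22]{CH22} A.~Chermak and E.~Henke. Fusion systems and localities -- a dictionary. {\em Adv. Math.} 410 (2022). arXiv:1706.05343.

\bibitem[Cra11]{Cra11} D.~A.~Craven. Normal subsystems of fusion systems. {\em J. London Math. Soc.} 84 (2011), 137--158.

\bibitem[COS17]{COS17} D.~A.~Craven, B.~Oliver and J.~Semeraro. Reduced fusion systems over $p$-groups with abelian subgroup of index $p$: II. {\em Adv. Math.} 322 (2017), 201--268.

\bibitem[FF09]{FF09} R.~J.~Flores and R.~M.~Foote. Strongly closed subgroups of finite groups. {\em Adv. Math.} 222 (2009), 453--484.

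\bibitem[Foo97]{Foo97} R.~Foote. A characterization of finite groups containing a strongly closed 2-subgroup. {\em Comm. Algebra} 25 (1997), 593--606.

\bibitem[Gla66]{Gla66} G.~Glauberman. Central elements in core-free groups. {\em J. Algebra} 4 (1966), 403--420.

\bibitem[Gol74]{Gol74} D.~Goldschmidt. 2-Fusion in finite groups. {\em Ann. of Math.} 99 (1974), 70--117.

\bibitem[Hen19]{Hen19} E.~Henke. Subcentric linking systems. {\em Trans. Amer. Math. Soc.} 371 (2019), 3325--3373.

\bibitem[HLL]{HLL} E.~Henke, A.~Libman and J.~Lynd. Punctured groups for exotic fusion systems. arXiv:2201.07160.

\bibitem[JLPW]{JLPW} C.~Jansen, K.~Lux, R.~Parker and R.~Wilson. {\em An Atlas of Brauer Characters}. Clarendon Press, 1995.

\bibitem[LS74]{LS74} V.~Landazuri and G.~Seitz. On the minimal degrees of projective representations of the finite Chevalley groups. {\em J. Algebra} 32 (1974), 418--443.

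\bibitem[MSW94]{MSW94} G.~Malle, J.~Saxl and T.~Weigel. Generation of classical groups. {\em Geom. Dedicata} 49 (1994), 85--116.

\bibitem[MS12]{MS12} U.~Meierfrankenfeld and B.~Stellmacher. The general FF-module theorem. {\em J. Algebra} 351 (2012), 1--63.

\bibitem[Nil79]{Nil79} R.~Niles. Pushing-up in finite groups. {\em J. Algebra} 57 (1979), 26--63.

\bibitem[OR21]{OR21} B.~Oliver and A.~Ruiz. Simplicity of fusion systems of finite simple groups. {\em Trans. Amer. Math. Soc.} 374 (2021). arXiv:2007.07578.

\bibitem[Ste86]{Ste86} B.~Stellmacher. Pushing up. {\em Arch. Math.} 46 (1986), 8--17.

\bibitem[Ste92]{Ste92} B.~Stellmacher. On the 2-local structure of finite groups. In {\em Groups, Combinatorics and Geometry}, Cambridge University Press, 1992, 159--182.

\bibitem[Tat64]{Tat64} J.~Tate. Nilpotent quotient groups. {\em Topology} 3, suppl.~1 (1964), 109--111.

\end{thebibliography}
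\end{document}
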